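\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\diver}{\mathop{\rm div}\nolimits}
\newcommand{\rot}{\mathop{\rm rot}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\SVect}{\text{\upshape SVect}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
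\numberwithin{equation}{section}

\begin{document}

\title[Generic wandering for the 3D Euler equation]{Generic wandering and avoidance of steady states\\ for the 3D Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed Riemannian 3-manifold and for every non-integer $k>1$, we find an open and dense set of divergence-free $C^k$ fields which are wandering points of the Euler flow, and whose trajectories remain at a positive $C^k$ distance from the set of \emph{all} stationary solutions. This removes the restrictions on the manifold, the steady state, the location of the initial condition and the regularity in the local non-mixing theorem of Khesin, Kuksin and Peralta-Salas. We also treat $C^\infty$ initial conditions. A generic smooth trajectory stays $C^1$-away from every steady state whose vorticity twists somewhere, and if it has an elliptic vortex line, then its $C^8$ closure contains no steady state at all. The proofs rest on a conservation law for short waves, and on the circulations and Birkhoff invariants of closed vortex lines.
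\end{abstract}

\maketitle

\section{Introduction}

Can the motion of an ideal fluid return to where it started, or come close to an equilibrium? In 2D there are wandering solutions~\cite{Na91,EFN}. In 3D their existence is Problem~30 of~\cite{KMS}, and the known results assert non-mixing: some open sets of velocity fields never meet under the evolution~\cite{KKP14,CT,Kh}. Khesin, Kuksin and Peralta-Salas~\cite{KKP20} proved that near certain shear flows on the 3-sphere a generic solution keeps away from the nearby equilibria. In this paper we prove the global form of their statement, on every manifold and in every H\"older space in which the equation has a local existence theory. We show at the same time that a generic solution in these spaces is wandering.

Let $M$ be a smooth, closed, connected and oriented Riemannian 3-manifold, and consider the Euler equation
\begin{equation}\label{euler}
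\p_tu+\nabla_uu=-\nabla p\,,\qquad \diver u=0\,.
\end{equation}
We write $\SVect^k(M)$ for the space of divergence-free $C^k$ fields, $\|\cdot\|_k$ for its norm, and $B_\epsilon(w;k)$ for its open balls. For non-integer $k>1$, each $v\in\SVect^k(M)$ generates a unique maximal solution $\cS_t(v)$, which is $C^1$ in space-time and bounded in $C^k$ on compact time intervals~\cite{EM70}. Integer exponents have to be excluded~\cite{BL}. All assertions about $\cS_t(v)$ refer to the times, positive or negative, at which it exists. By the theorems of Helmholtz and Kelvin, the particle flow $\phi_t$ of the solution satisfies
\begin{equation}\label{kelvin}
\rot\cS_t(v)=(\phi_t)_*\rot v\,,
\end{equation}
and preserves the circulation of the velocity along loops. A steady state $u$ has a Bernoulli function $\cB$, with $u\times\rot u=\nabla\cB$, and commutes with $\rot u$.

The main theorem of~\cite{KKP20} concerns a nondegenerate shear flow $u_0$ on the round $\mathbb S^3$ and a non-integer $k>10$. For small $\epsilon$ and $\eta$, it gives an open and dense set of fields in $B_\epsilon(u_0;k)$ whose trajectories stay at a positive $C^k$ distance from the steady states in $B_\eta(u_0;k)$. On $\T^3$ only the distance to $u_0$ itself is controlled there. Our main result is the following.

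\begin{theorem}\label{T:A}
For any $M$ and any non-integer $k>1$ there is a constant $c_*>0$ with the following property. Every ball $B_\epsilon(u_0;k)\subset\SVect^k(M)$ contains a ball $W$ of radius $c_*\epsilon$ such that for all $w\in W$:
\begin{enumerate}
\item $\|\cS_t(w)-\widetilde u\|_k\ge c_*\epsilon$ for all $t$ and every steady state $\widetilde u\in\SVect^k(M)$;
\item $\|\cS_t(w)-w'\|_k\ge c_*\epsilon$ for all $t\neq0$ and every $w'\in W$.
\end{enumerate}
In particular, an open and dense subset of $\SVect^k(M)$ consists of wandering points whose trajectories stay at a positive distance from the set of all steady states.
\end{theorem}

The linear dependence on $\epsilon$ is optimal, as one sees by taking $u_0$ steady and $t=0$.

The fields in $W$ are no smoother than $C^k$, and the proof uses that distances are measured in the top norm. For small $t$, item (2) reflects the known discontinuity of the Euler flow in H\"older norms, cf.~\cite{MY,LY}; its content is that the bound holds for all times. The next two theorems do not depend on roughness. They allow smooth data and weaker norms.

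We call a $C^2$ steady state \emph{twisting} if the rotation number of its vorticity is non-constant along some family of regular Bernoulli tori (Definition~\ref{D:twist}). Nothing is required of it elsewhere on $M$. Let $\mathcal T$ be the set consisting of the twisting steady states and of the fields with $\rot u=\lambda u$ for a constant $\lambda$.

\begin{theorem}\label{T:B}
Let $k>2$ be non-integer, or $k=\infty$. There is a residual set $\cR\subset\SVect^k(M)$ such that for every $v\in\cR$ and every $C^1$-compact set $K\subset\mathcal T$ there is $\delta>0$ with
$$
\|\cS_t(w)-\widetilde u\|_{1}\ge\delta
$$
for all $t$, all $\widetilde u\in K$, and all $w\in\SVect^k(M)$ sufficiently $C^2$-close to $v$.
\end{theorem}

For $K$ one can take all steady states in a small closed $C^k$ ball ($k<\infty$) around any twisting one, and nondegenerate shear flows on $\mathbb S^3$ and $\T^3$ are twisting (Remark~\ref{R:open}). So Theorem~\ref{T:B} also contains the results of~\cite{KKP20}, now with the distance measured in $C^1$.

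Finally, let $\cE\subset\SVect^\infty(M)$ be the open set of smooth fields that have an elliptic closed vortex line. For such data we need no hypothesis on the dynamics of the steady state.

\begin{theorem}\label{T:C}
For every $R>0$ there is an open and dense set of $v\in\cE$ for which
\begin{equation}\label{dR}
d_R(v):=\inf\big\{\|\cS_t(v)-\widetilde u\|_8:\ t,\ \widetilde u\text{ steady},\ \|\widetilde u\|_8\le R\big\}>0\,.
\end{equation}
Hence, for a residual set of $v\in\cE$, the $C^8$ closure of the trajectory contains no steady state. The closure of $\cE$ contains all smooth fields that are sufficiently $C^2$-close to any given twisting steady state.
\end{theorem}

The exponent $8$ is not optimized. One case of the $C^\infty$ problem is left open. For generic data outside $\overline\cE$ we do not exclude accumulation at steady states outside $\mathcal T$. We also make no claim about wandering in the $C^\infty$ topology.

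To prove Theorem~\ref{T:A} we mark a dense set of particles and directions by wave packets of exact regularity $C^k$. Their amplitudes obey the short-wave equations of Friedlander--Vishik~\cite{FV} and Lifschitz--Hameiri~\cite{LH}, which we justify here for nonlinear H\"older solutions. These equations have a well-known conserved determinant, so the marks cannot all fade, whereas a steady state cannot carry them. The use of singularities to detect irreversibility goes back to Shnirelman~\cite{Sh97}. The closest wandering result is that of Enciso, Fern\'andez and Nualart~\cite{EFN}, who mark particles by jumps of the vorticity near certain 2D equilibria on annular domains.

Theorem~\ref{T:B} comes from comparing the circulations of the two Poincar\'e--Birkhoff orbits born from a resonant torus, in the spirit of Mather's criterion~\cite{Ma86}. For Theorem~\ref{T:C} we show that a limiting steady state would locally be a Beltrami field, and that Beltrami fields are too regular to have generic dynamics. Enciso and Peralta-Salas~\cite{EP} used this strategy to find locally generic fields in axisymmetric toroidal domains that are not \emph{conjugate} to an equilibrium. Here we must handle limits of conjugates, with no control of the conjugacies.

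{\it Notation.} We write $\omega=\rot u$ and $\alpha=u^\flat$, so that $d\alpha$ is the flux form of $\omega$. Dot and cross products of complex vectors are bilinear. The symbol $O(h^\infty)$ means $O(h^N)$ for every $N$.

\section{Short-wave amplitudes of H\"older fields}\label{S:2}

In this section and the next, $k>1$ is a fixed non-integer. Put $k_1=\min\{1,k-1\}$ and fix exponents
$$
\frac{k}{k+k_1}<\vt<\vt'<1\,.
$$
Then $\vt(k+k_1)>k$ and $\vt k>k-1$.

\subsection{Oscillatory integrals}

\begin{definition}
A \emph{family of windows} is a family of pairs $(h,\chi)$, with $h>0$ and $\chi\in C_c^\infty(\R^3)$, such that $\chi$ is supported in $\{|y|\le Ch^{\vt}\}$ and $\|\nabla^l\chi\|_{L^1}\le C_lh^{-\vt'l}$ for all $l\ge0$. The constants do not depend on the pair.
\end{definition}

For $\xi\in\R^3\setminus\{0\}$ and a function $f$ on a fixed ball $D$ centred at the origin, set
$$
\lan f\ran=\int f(y)\,\chi(y)\,e^{-i\xi\cdot y/h}\,dy\,.
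$$

\begin{lemma}\label{L:osc}
The following estimates hold as $h\to0$, uniformly for $\xi$ in compact sets and $f$ in bounded sets.
\begin{itemize}
\item[(a)] If $f\in C^s$ with $s>0$ non-integer, then
$$|\lan f\ran|\le C(s,D)\,\|\chi\|_{L^1}(h/|\xi|)^s\|f\|_s+O(h^\infty)\,.$$
\item[(b)] If moreover $s>1$, then $\lan\p_lf\ran=ih^{-1}\xi_l\lan f\ran+o(h^{s-1})$.
\item[(c)] If $f$ is a smooth function plus $O(|y|^s)$, then $\lan f\ran=O(h^{\vt s})$.
\end{itemize}
\end{lemma}

\begin{proof}
After a cutoff, $f$ is compactly supported in $\R^3$. Take a Schwartz function whose Fourier transform is $1$ near the origin and vanishes for $|\eta|\ge1/2$. Rescale it to the length $h/|\xi|$, and let $f_1$ be its convolution with $f$. Its moments of positive order vanish, so $|f-f_1|\le C(h/|\xi|)^s\|f\|_s$ by Taylor's formula. The function $\hat f_1$ is bounded and supported in $\{|\eta|\le|\xi|/2h\}$, where $\hat\chi(\xi/h-\eta)=O(h^{(1-\vt')N})$ for every $N$. Thus $\lan f_1\ran=O(h^\infty)$, which gives (a).

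For (b), integrate by parts and apply (a) with the windows $h^{\vt'}\p_l\chi$; the error is $O(h^{s-\vt'})$. For (c), use (a) on the smooth part and the support of $\chi$ on the remainder.
\end{proof}

\subsection{Amplitudes and steady states}

A \emph{frame} at $x\in M$ is a linear map $L:\R^3\to T_xM$ of determinant $1$. Frames form a manifold of dimension $11$. The \emph{wave vector} $\xi_L\in T_xM$ is defined by $\xi_L\cdot Ly=y_3$. Given a family of windows with $\|\chi\|_{L^1}=1$, we define the \emph{amplitude} of $v\in\SVect^k(M)$ by
$$
b(v;L)=h^{-k}\int(\exp_x^*v)(Ly)\,\chi(y)\,e^{-iy_3/h}\,dy\ \in\ T_xM\otimes\C\,.
$$
In normal coordinates at $x$ this is $h^{-k}\lan v\ran$, with the window $\chi\circ L^{-1}$ and $\xi=\xi_L$. In these coordinates $\sum\p_lv^l=-v\cdot\nabla\log\sqrt{\det g}$ is of class $C^k$. So Lemma~\ref{L:osc}(a) and (b) give
\begin{equation}\label{bound}
|b(v;L)|\le C_0\,|\xi_L|^{-k}\|v\|_k+o(1)\,,\qquad \xi_L\cdot b(v;L)=o(1)\,,
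\end{equation}
uniformly on compact sets of frames. It is essential that $C_0\ge1$ depends only on $M$ and $k$, and not on $L$. For a smooth field, $b(v;L)=o(1)$.

The pressure of a solution of~\eqref{euler} satisfies $\Delta p=-\tr\big((\nabla u)^2\big)-{\rm Ric}(u,u)$. By Schauder's estimates it is bounded in $C^{k+1}$ on compact time intervals.

\begin{lemma}\label{L:steady}
Let $\widetilde u\in\SVect^k(M)$ be steady, and let $L$ be a frame at $x$ with $\xi_L\cdot\widetilde u(x)\ne0$. Then $b(\widetilde u;L)=o(1)$.
\end{lemma}

\begin{proof}
Let $U$ and $P$ be the velocity and the pressure in normal coordinates at $x$, and let $\Gamma$ denote the Christoffel symbols. Then
$$
U(0)\cdot\nabla U=-(U-U(0))\cdot\nabla U-\Gamma(U,U)-g^{-1}\nabla P\,.
$$
By Taylor's formula, the right-hand side is a smooth function plus $O(|y|^k)$. Lemma~\ref{L:osc}(b) and (c) now give
$h^{-1}(\xi_L\cdot U(0))\lan U\ran=o(h^{k-1})+O(h^{\vt k})=o(h^{k-1})$.
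\end{proof}

\subsection{Transport of amplitudes}

Put $c(v;L)=L^{-1}\big(\xi_L\times b(v;L)\big)$. Its third component vanishes, so we regard it as a vector in $\C^2$. For $c,c'\in\C^2$ we have
\begin{equation}\label{cross}
Lc\times Lc'=\det(c,c')\,\xi_L\,.
\end{equation}
Hence, if $c$ and $c'$ come from amplitudes $b$ and $b'$, then
\begin{equation}\label{det}
|\det(c,c')|\le|\xi_L|\,|b|\,|b'|\,.
\end{equation}
The particle flow of a solution moves a frame $L$ at $x$ to the frame $L_t=D\phi_t(x)L$ at $\phi_t(x)$.

\begin{proposition}\label{P:transport}
Let $w\in\SVect^k(M)$. For each frame $L$ at $x$ and each fixed $t$,
$$
c(\cS_t(w);L_t)=G(t;L)\,c(w;L)+o(1)\qquad\text{as }h\to0\,.
$$
Here $G(t;L)\in SL_2(\R)$ is the solution of
\begin{equation}\label{G}
\dot G=\nu JQ(t)G\,,\quad G(0)={\rm Id}\,,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad \nu=\xi_L\cdot\rot w(x)\,,
\end{equation}
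and $Q(t)$ is the matrix of the positive definite form $|L_tc|^2/|\xi_{L_t}|^2$ on $\R^2$.
\end{proposition}

\begin{proof}
Let $u=\cS_t(w)$ and $x(t)=\phi_t(x)$. Take a parallel orthonormal frame $E(t)$ along $x(t)$, and use the moving normal coordinates $\Xi_t(y)=\exp_{x(t)}(E(t)y)$. Set $U=\Xi_t^*u$, $P=p\circ\Xi_t$ and $Z=(D\Xi_t)^{-1}\p_t\Xi_t$. The Euler equation becomes
\begin{equation}\label{moving}
\p_tU+(U-Z)\cdot\nabla U+U\cdot\nabla Z+\Gamma(U,U)+g^{-1}\nabla P=0\,.
\end{equation}
The field $Z$ is smooth in $y$, and $Z(t,0)=U(t,0)$. Moreover $\nabla Z(t,0)=0$, because $E$ is parallel. Let $A(t)$ be the Jacobian matrix of $U$ at $y=0$; it is traceless.

Write $f\approx0$ if $f$ is a smooth function of $y$ plus $O(|y|^{k+k_1})$, with bounds uniform on compact time intervals. Split $U=U_0+U_1$, where $U_0$ is the Taylor polynomial of degree $[k]$, so that $U_1=O(|y|^k)$ and $\nabla U_1=O(|y|^{k-1})$. Since $\nabla Z$, $\Gamma$ and $g^{-1}-{\rm Id}$ are smooth and vanish at the origin,
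$$
U\cdot\nabla Z\approx0\,,\qquad\Gamma(U,U)\approx0\,,\qquad g^{-1}\nabla P\approx\nabla P\,.
$$
The field $V=U-Z-Ay$ is $O(|y|^{1+k_1})$, and $V-U_1$ is smooth. Therefore
$$
V\cdot\nabla U\approx V\cdot\nabla U_0\approx U_1\cdot\nabla U_0\approx AU_1\approx AU\,.
$$
Thus~\eqref{moving} reduces to
\begin{equation}\label{linear}
\p_tU+(Ay)\cdot\nabla U+AU+\nabla P\approx0\,.
\end{equation}

Identify $T_{x(t)}M$ with $\R^3$ by means of $E(t)$. Then $\dot L_t=AL_t$, and $\xi=\xi_{L_t}$ satisfies $\dot\xi=-A^T\xi$. The test function $\chi(L_t^{-1}y)e^{-i\xi\cdot y/h}$ is transported by the divergence-free field $Ay$. We integrate~\eqref{linear} against it, applying Lemma~\ref{L:osc}(c) to the error and Lemma~\ref{L:osc}(b) to $P\in C^{k+1}$. For $b=b(u(t);L_t)$ this shows that $\dot b+Ab$ is a multiple of $\xi$, up to $o(1)$.

Since $A$ is traceless, $A(\xi\times b)=-A^T\xi\times b-\xi\times A^Tb$. Also $(A-A^T)b=\omega\times b$, with $\omega$ evaluated at $x(t)$. So $\Omega=\xi\times b$ satisfies
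$$
\dot\Omega=A\Omega-\xi\times(\omega\times b)+o(1)=A\Omega+(\xi\cdot\omega)\,b+o(1)\,,
$$
where we used $\xi\cdot b=o(1)$. By~\eqref{kelvin}, $\xi\cdot\omega=\nu$ at all times. As $b=-\xi\times\Omega/|\xi|^2+o(1)$, the vector $c=L_t^{-1}\Omega$ satisfies
$$
\dot c=\nu d+o(1)\,,\qquad d=-L_t^{-1}(\xi\times L_tc)/|\xi|^2\,.
$$
By~\eqref{cross}, $\det(c',d)=-L_tc'\cdot L_tc/|\xi|^2$ for all $c'\in\R^2$, that is, $d=JQc$. Gronwall's lemma completes the proof, and $\det G=1$ because $\tr JQ=0$.
\end{proof}

\section{Proof of Theorem~\ref{T:A} on generic wandering}

\noindent{\bf Step 1:} We first construct windows that do not see a given field. Fix a nonzero function $\psi\ge0$ in $C_c^\infty((0,1)^3)$ with $\int\psi^2=2\int\psi$. For small $h$, let $N=[h^{\vt-\vt'}]$. Given signs $\sigma_1,\dots,\sigma_N\in\{\pm1\}$, set
\begin{equation}\label{window}
\zeta(y)=\sum_{l=1}^N\sigma_l\,\psi(h^{-\vt'}y-le_1)\,,\qquad\chi=\zeta/\|\zeta\|_{L^1}\,.
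\end{equation}
All these pairs $(h,\chi)$ form a single family of windows.

\begin{lemma}\label{L:random}
Let $f\in\SVect^k(M)$, let $\mathcal K$ be a compact set of frames, and let $\eta>0$. For every sufficiently small $h$ there are signs such that $|b(f;L)|\le\eta$ for all $L\in\mathcal K$.
\end{lemma}

\begin{proof}
We have $b(f;L)=N^{-1}\sum_l\sigma_lb^l(L)$, where $b^l$ is the amplitude defined by the $l$-th bump alone, normalized in $L^1$. These bumps also form a family of windows, so $|b^l|\le C$ on $\mathcal K$ by~\eqref{bound}. Choose the signs independently and uniformly at random. By Hoeffding's inequality, for each $L\in\mathcal K$ the probability that $|b(f;L)|>\eta/2$ is at most $Ce^{-\eta^2N/C}$.

Since $f\in C^1$, the function $L\mapsto|b(f;L)|$ is $Ch^{-k}$-Lipschitz on $\mathcal K$, whatever the signs. It is therefore enough to have the bound $\eta/2$ on a net of $O(h^{-11k})$ frames. As $N$ grows like a power of $1/h$, this holds with probability tending to $1$.
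\end{proof}

\noindent{\bf Step 2:} We now construct the centre of $W$. Let $L^1,L^2,\dots$ be a dense sequence of orthonormal frames, based at points $x_1,x_2,\dots$. Give each $n\ge1$ a label $(i,j)\in\mathbb N\times\{1,2\}$, using every label infinitely often.

Suppose that a window $(h_n,\chi_n)$ of the form~\eqref{window} has been chosen, and denote the corresponding amplitudes by $b_n$ and $c_n$. If $n$ has the label $(i,j)$, use the normal coordinates $\exp_{x_i}(L^iy)$ to define
$$
z_n=(\det g)^{-1/2}\big(\p_3S_n\,\p_j-\p_jS_n\,\p_3\big)\,,\qquad S_n=h_n^{k+1}\zeta_n(y)\sin(y_3/h_n)\,.
$$
This is a smooth divergence-free field, supported within distance $Ch_n^\vt$ of $x_i$. It satisfies $\|z_n\|_l\le C_lh_n^{k-l}$ for all integers $l\ge0$, and
$z_n=h_n^k\zeta_n\cos(y_3/h_n)\,\p_j+o(h_n^k)$.
We have $\int\zeta_n\chi_n=2$, while $\int\zeta_n\chi_ne^{-2iy_3/h_n}\to0$ by one integration by parts. Hence $b_n(z_n;L^i)=L^ie_j+o(1)$.

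If $h_{n+1}\le h_n/2$ for all $n$, then $\|\sum z_n\|_k\le C_1$, where $C_1\ge1$ depends only on $M$ and $k$. Indeed, put $\beta=k-[k]$. Over a distance $d$, the derivatives of order $[k]$ of the sum vary by at most $C\sum_n\min\{h_n^\beta,dh_n^{\beta-1}\}\le Cd^\beta$.

Let $\epsilon_1=\epsilon/(2C_1)$, and let $\mathcal K_n$ be a compact exhaustion of the manifold of frames. Using Lemma~\ref{L:random}, choose the windows inductively so that $h_n\le h_{n-1}/n$ and
$$
\Big|b_n\Big(u_0+\epsilon_1\sum_{l<n}z_l;\,L\Big)\Big|\le\frac1n\qquad\text{for }L\in\mathcal K_n\,.
$$
Set $v_0=u_0+\epsilon_1\sum z_n$. The terms with $l>n$ contribute $O(h_{n+1}^k/h_n^k)=o(1)$ to $b_n(v_0;L)$. Hence, as $n\to\infty$ through the indices with label $(i,j)$,
\begin{equation}\label{marks}
b_n(v_0;L^i)\to\epsilon_1L^ie_j\,,\qquad b_n(v_0;L)\to0\ \text{ if $L$ is not based at }x_i\,.
\end{equation}
We define
$$
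\delta=2^{-k}\epsilon_1/C_0\,,\qquad W=B_{\delta/2}(v_0;k)\subset B_\epsilon(u_0;k)\,,
$$
and prove the theorem with $c_*\epsilon=\delta/2$. From now on we fix $w\in W$ and a time $t$.
\medskip

\noindent{\bf Step 3:} The marks do not all fade. Call an orthonormal frame $L$ \emph{good} if $|\xi_{L_t}|>1/2$. This is an open condition. There are good frames at every point, because $\xi_{L_t}=(D\phi_t)^{-T}\xi_L$ and $\det D\phi_t=1$.

\begin{lemma}\label{L:fade}
Let $L^i$ be good. Suppose that $f\in\SVect^k(M)$ satisfies $b_n(f;L^i_t)\to0$ along the indices with labels $(i,1)$ and $(i,2)$. Then $\|\cS_t(w)-f\|_k\ge\delta$.
\end{lemma}

\begin{proof}
For $j=1,2$, take a sequence of indices with label $(i,j)$ along which
$$
b_n(w;L^i)\to b^{(j)}\,,\qquad b_n(\cS_t(w);L^i_t)\to\widetilde b^{(j)}\,.
$$
Let $c^{(j)}$ and $\widetilde c^{(j)}$ be the corresponding limits of $c_n$. By~\eqref{bound} and~\eqref{marks}, we have $|b^{(j)}-\epsilon_1L^ie_j|\le C_0\delta/2\le\epsilon_1/4$. Therefore
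\begin{equation}\label{indep}
|\det(c^{(1)},c^{(2)})|\ge\epsilon_1^2/2\,.
\end{equation}
By Proposition~\ref{P:transport}, the pair $\widetilde c^{(1)},\widetilde c^{(2)}$ has the same determinant. Put $\xi=\xi_{L^i_t}$. Then~\eqref{det} gives $|\widetilde b^{(j)}|\ge\epsilon_1(2|\xi|)^{-1/2}$ for at least one $j$. Applying~\eqref{bound} to $\cS_t(w)-f$, we get
$$
C_0\|\cS_t(w)-f\|_k\ge2^{-1/2}|\xi|^{k-1/2}\epsilon_1\ge2^{-k}\epsilon_1\,.\qedhere
$$
\end{proof}

Item (1) follows at once. Let $\widetilde u\not\equiv0$ be steady. The good frames $L$, based at points $x$, with $\xi_{L_t}\cdot\widetilde u(\phi_t(x))\ne0$ form a nonempty open set of orthonormal frames. This set contains some $L^i$, so Lemmas~\ref{L:steady} and~\ref{L:fade} give $\|\cS_t(w)-\widetilde u\|_k\ge\delta$. If $\widetilde u\equiv0$, any good $L^i$ will do.
\medskip

\noindent{\bf Step 4:} It remains to prove item (2). Let $t\ne0$. We claim that $\phi_t\ne{\rm id}$.

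Suppose otherwise. Then $L_t=L$ for all frames, and by~\eqref{kelvin} the field $\cS_t(w)-w$ is harmonic, hence smooth. In the proof of Lemma~\ref{L:fade} we then have $\widetilde c^{(j)}=c^{(j)}$, so~\eqref{indep} forces $G(t;L^i)={\rm Id}$ for every $i$. By continuity, $G(t;L)={\rm Id}$ for every orthonormal frame.

The field $w$ is not smooth, since its amplitudes do not tend to zero. So it is not harmonic, and $\rot w(x)\neq0$ at some point $x$. Choose orthonormal frames at $x$ for which $\nu$ is nonzero and tends to $0$. By~\eqref{G},
$$
G(t;L)={\rm Id}+\nu J\int_0^tQ(s)\,ds+O(\nu^2)\,.
$$
The integral is a definite matrix, uniformly in $L$. Thus $G(t;L)\ne{\rm Id}$ for small $\nu\ne0$, and the claim follows.

Consequently there is a good frame $L^i$ with $\phi_t(x_i)\ne x_i$. By~\eqref{marks}, Lemma~\ref{L:fade} applies with $f=v_0$. So $\|\cS_t(w)-v_0\|_k\ge\delta$, and $\|\cS_t(w)-w'\|_k\ge\delta/2$ for all $w'\in W$. This completes the proof. \qed

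\section{Twisting steady states and the proof of Theorem~\ref{T:B}}

\subsection{Closed vortex lines}

A \emph{closed vortex line} of $u\in\SVect^2(M)$ is a nonconstant periodic trajectory $\gamma$ of $\omega$, taken with one of its periods. It is \emph{simple} if that period is minimal. Its \emph{circulation} is $\cA(\gamma)=\int_\gamma\alpha$. Its return map preserves the area form $d\alpha$. The line is \emph{nondegenerate} if $1$ is not a multiplier of the return map, and \emph{elliptic} if the multipliers are not real.

By~\eqref{kelvin} and Kelvin's theorem, $\phi_t$ maps the closed vortex lines of $v$ bijectively onto those of $\cS_t(v)$. It preserves periods and circulations, and conjugates the return maps by area-preserving maps.

The following variant of the Kupka--Smale theorem is proved in Appendix~\ref{app}.

\begin{lemma}\label{L:generic}
Let $k$ be as in Theorem~\ref{T:B}, and let $T>0$. Let $\cO_T\subset\SVect^k(M)$ be the set of fields whose closed vortex lines with period at most $T$ and $|\cA|\ge1/T$ are nondegenerate and have pairwise distinct circulations. Then $\cO_T$ is open and dense. Moreover, in a $C^2$-neighbourhood of each $v\in\cO_T$, the differences of these circulations are bounded away from zero.
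\end{lemma}

\subsection{Fields close to a twisting steady state}

Let $u\in\SVect^2(M)$ be steady, so that $\cB\in C^2$. A component of a level set of $\cB$ on which $d\cB\ne0$ is framed by $u$ and $\omega$, and so is a torus. It belongs to a $C^2$ family of such tori $T_s$. The form $\alpha$ is closed on each of them, and we put
$$
\pi(s)=[\alpha|_{T_s}]\in H^1(\T^2;\R)\,.
$$
We can write $d\alpha=ds\wedge\beta_s$, where $\beta_s$ is a $C^1$ family of closed nonvanishing $1$-forms on $\T^2$. The vortex lines on $T_s$ are the leaves of $\beta_s$. By Stokes' theorem $\pi'(s)=[\beta_s]\ne0$. So $\pi$ is a $C^2$ curve, and the slope of $\pi'$ gives the rotation number of $\omega$.

\begin{definition}\label{D:twist}
The steady state $u$ is \emph{twisting} if, for some such family of tori, the curve $\pi$ is not contained in a straight line.
\end{definition}

\begin{remark}\label{R:open}
The twist condition in the definition of nondegenerate shear flows in~\cite{KKP20} says that $\det(\pi',\pi'')\neq0$, so these flows are twisting.

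Twisting is a $C^1$-open condition among steady states. Indeed, the Bernoulli function of a $C^1$-close steady state is $C^1$-close to $\cB$, so its level tori and its curve $\pi$ are close to those of $u$, and three non-collinear points remain non-collinear. For finite $k>2$, the steady states in a small closed $C^k$ ball around a twisting $C^k$ steady state therefore form a $C^1$-compact subset of $\mathcal T$.
\end{remark}

We use the Poincar\'e--Birkhoff theorem in the following form~\cite{BN}. Suppose that a homeomorphism of the closed annulus is isotopic to the identity, preserves a continuous area form, and has a lift that moves the two boundary lines in opposite directions. Then it has at least two fixed points.

\begin{proposition}\label{P:two}
Let $u$ be a twisting steady state. There are $T>0$ and $\cA_0\ne0$ with the following properties.
\begin{enumerate}
\item For each $\eta>0$, every $w\in\SVect^2(M)$ sufficiently $C^1$-close to $u$ has two distinct closed vortex lines of period at most $T$ whose circulations are within $\eta$ of $\cA_0$.
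\item Every $w\in\cO_T$ sufficiently $C^2$-close to $u$ has an elliptic closed vortex line.
\end{enumerate}
\end{proposition}

\begin{proof}
There is an interval on which $\det(\pi',\pi'')\ne0$. On a subinterval we also have $\det(\pi,\pi')\ne0$, since otherwise $\pi$ would locally lie on a line through the origin. Choose there a point, say $s=0$, at which $\pi'$ has a rational direction.

Then $\beta_0$ is a constant multiple of $d\theta$, for a $C^2$ submersion $\theta:\T^2\to\R/\Z$ with connected fibres. Complete $\theta$ to coordinates $(\theta,\tau)\in(\R/\Z)^2$ with $d\tau(\omega)>0$ on $T_0$, and write $\pi=p(s)[d\theta]+q(s)[d\tau]$. By construction,
$$
p'(0)\ne0\,,\qquad q'(0)=0\,,\qquad q''(0)\ne0\,,\qquad\cA_0:=q(0)\ne0\,.
$$

For small $s_0$, the annulus $\{\tau=0,\ |s|\le2s_0\}$ is a cross-section of $\omega$. Its return map is $f(\theta,s)=(\theta+\Delta,s)$, where $|\Delta|<1/2$ and
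$$
q'(s)+\int_\theta^{\theta+\Delta}\beta_s(\p_\theta)\,d\theta=0\,.
$$
Thus $\Delta$ vanishes exactly at $s=0$, and changes sign there.

Let $\chi(s)$ equal $1$ for $|s|\le s_0$ and vanish near $\pm2s_0$. Let $\hat\omega$ be the $C^1$ field whose flux form is $d\big(\alpha+\chi(s)(w^\flat-\alpha)\big)$. It equals $\omega$ near the boundary tori and $\rot w$ for $|s|\le s_0$. It tends uniformly to $\omega$ as $w\to u$ in $C^1$. Its return map $\hat f$ is an area-preserving diffeomorphism of the annulus, and $\hat f\to f$ uniformly because $\omega$ is Lipschitz.

By the Poincar\'e--Birkhoff theorem, $\hat f$ has two fixed points. As $w\to u$, all fixed points of $\hat f$ tend to the circle $s=0$. Their trajectories are therefore closed vortex lines of $w$, and they approach in $C^1$ the closed vortex lines of $u$ on $T_0$. The latter have bounded periods and circulation $\cA_0$. This proves (1). We enlarge $T$ so that $T>2/|\cA_0|$.

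In case (2), the fixed points of $\hat f$ are nondegenerate. Their indices add up to the Euler characteristic of the annulus, which is $0$. So one of them has index $+1$, that is, $\tr D\hat f<2$. On $s=0$ the matrix $Df$ is unipotent, and $\hat f$ is now $C^1$-close to $f$. The trace is therefore close to $2$, and this fixed point is elliptic.
\end{proof}

\subsection{Proof of Theorem~\ref{T:B}}

For each eigenvalue $\lambda$ of $\rot$, and for $\lambda=0$, put
$$
F_\lambda(v)=\int_M\big(v\cdot\rot v-\lambda|v|^2\big)\,.
$$
This is a first integral of~\eqref{euler}, being a combination of helicity and energy. It is a nonzero $C^1$-continuous quadratic form, so $\{F_\lambda\ne0\}$ is open and dense. Let $\cR$ be the intersection of these countably many sets and of the sets $\cO_T$, $T\in\mathbb N$. Fix $v\in\cR$. By compactness it suffices to treat $K=\{u\}$.

If $\rot u=\lambda u$, then $F_\lambda(u)=0\ne F_\lambda(v)$, and the assertion follows.

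If $u$ is twisting, take $T$ and $\cA_0$ from Proposition~\ref{P:two}, with $T>2/|\cA_0|$ an integer. Let $\eta_0>0$ be the lower bound that Lemma~\ref{L:generic} gives in a $C^2$-neighbourhood of $v$. Apply Proposition~\ref{P:two}(1) with $\eta=\frac13\min\{\eta_0,|\cA_0|\}$. If some $\cS_t(w)$ were sufficiently $C^1$-close to $u$, then $\cS_t(w)$, and hence $w$, would have two closed vortex lines of period at most $T$, with $|\cA|\ge1/T$ and circulations differing by less than $\eta_0$. This is impossible for $w$ in that neighbourhood. \qed

\section{Elliptic vortex lines and the proof of Theorem~\ref{T:C}}

\subsection{Moser lines}

Let $\gamma$ be a simple elliptic vortex line of a $C^7$ field, with rotation number $\rho_0\in\R/\Z$. Assume that $l\rho_0\ne0$ for $1\le l\le4$. There are polar coordinates $(\theta,I)$ on a transversal disc, with $\theta\in\R/\Z$ and area form $dI\wedge d\theta$, in which the return map has the Birkhoff normal form
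\begin{equation}\label{BNF}
(\theta,I)\mapsto\big(\theta+\rho_0+\rho_1I+O(I^{3/2}),\ I+O(I^{5/2})\big)\,.
\end{equation}
If the field is smooth and $\rho_0$ is irrational, one can achieve $(\theta+\rho(I),I)+O(I^\infty)$ with $\rho$ smooth. The Taylor coefficients $\rho_N$ of $\rho$ are the \emph{Birkhoff invariants} of $\gamma$. They do not change under area-preserving conjugacies.

We call $\gamma$ a \emph{Moser line} if it satisfies the above nonresonance condition, $\rho_1\ne0$ and $\cA(\gamma)\ne0$. The map~\eqref{BNF} is then a monotone twist map in a punctured disc. We need two classical theorems.

\begin{itemize}
\item[(M)] (Moser~\cite{Moser}.) A Moser line has arbitrarily small neighbourhoods that are invariant solid tori. Their boundaries carry minimal flows and persist, with this property, under $C^7$-small perturbations of the velocity. Likewise, in a smooth integrable region with nonzero twist, each torus with Diophantine rotation number persists under $C^\infty$-small perturbations, with a minimal flow of the same rotation number.
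\item[(B)] (Birkhoff, see~\cite[Chapter I]{He83}.) An essential invariant circle of an area-preserving monotone twist map is a Lipschitz graph over $\theta$. The Lipschitz constant is controlled by the $C^1$ norms of the map and of its inverse, and by a lower bound for the twist.
\end{itemize}

\begin{lemma}\label{L:limit}
Let $w_n\to u$ in $C^7$, and let $\gamma_n$ be a Moser line of $w_n$. Suppose that the period, the circulation, $\rho_0$ and $\rho_1$ of $\gamma_n$ converge to the values they take on some Moser line. Then a subsequence of $\gamma_n$ converges to a Moser line of $u$ with these limit values.
\end{lemma}

\begin{proof}
A subsequence converges in $C^1$ to a periodic trajectory $\gamma$. It is nonconstant because its circulation is not zero, and nondegenerate because the multipliers converge. If it covered a simple line several times, that line would be nondegenerate too. By uniqueness of continuation, $\gamma_n$ would then be a multiple cover as well. So $\gamma$ is simple. Finally, $\rho_1$ depends continuously on the $3$-jets of the return map and of the area form.
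\end{proof}

\begin{lemma}\label{L:flat}
Let $u$ be a $C^7$ steady state that is not twisting, and put $\kappa=u\cdot\omega/|\omega|^2$ where $\omega\ne0$. Then along every Moser line $\gamma$ of $u$,
\begin{equation}\label{belt}
u\times\omega=0\qquad\text{and}\qquad d\kappa=0\,.
\end{equation}
\end{lemma}

\begin{proof}
The linearized return map fixes no nonzero covector. Since $\cB$ is a first integral of $\omega$, we get $d\cB=0$ on $\gamma$, which is the first equation.

The transverse Hessian of $\cB$ is invariant under an elliptic linear map, so it is either definite or zero. Suppose it is definite. Then the nearby levels of $\cB$ are regular tori around $\gamma$. By~\eqref{BNF}, their rotation numbers differ from $\rho_0$ and tend to $\rho_0$. So $u$ is twisting, contrary to the hypothesis.

Thus the Hessian is zero. The field $X=u-\kappa\omega$ has length $|\nabla\cB|/|\omega|$, so it vanishes to second order on $\gamma$. The same holds for $[\omega,X]$, because $\omega$ is tangent to $\gamma$. Since $[\omega,u]=0$, we have $d\kappa(\omega)\,\omega=-[\omega,X]$, so $d\kappa(\omega)$ vanishes to second order on $\gamma$ too. Hence, along $\gamma$, the covector $d\kappa$ annihilates $\omega$ and is invariant under its flow. It must therefore be zero.
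\end{proof}

\begin{lemma}\label{L:beltrami}
For each irrational $\rho_0$ there are constants $C_N(\rho_0)$ with the following property. Suppose that a divergence-free field satisfies $\rot u=\lambda u$, with $\lambda$ constant, near a simple elliptic vortex line $\gamma$ of rotation number $\rho_0$. Then $|\rho_N|\le C_N(\rho_0)$ for all but finitely many $N$.
\end{lemma}

\begin{proof}
For $l\in\mathbb N$, consider the pairs $(u,\gamma)$ such that the equation and the bound $|u|\le l$ hold in the $1/l$-neighbourhood of $\gamma$, both $|\lambda|$ and the period are at most $l$, and $|\omega|\ge1/l$ on $\gamma$. Every pair belongs to one of these classes.

The form $\alpha$ solves the elliptic equation $\Delta\alpha=\lambda^2\alpha$, where $\Delta$ is the Hodge Laplacian. Interior estimates bound each derivative of $u$ near $\gamma$, uniformly in the class. So each finite jet of the return map and of the area form stays in a compact set, with the area form bounded below. For fixed $\rho_0$, the invariant $\rho_N$ is a continuous function of such a jet. Hence $|\rho_N|\le C(N,l)$, and we take $C_N(\rho_0)=\max_{l\le N}C(N,l)$.
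\end{proof}

Below we perturb a field by adding a $1$-form to its dual form, and then an exact form to restore incompressibility. The second operation is continuous in $C^\infty$ and in H\"older spaces, and changes neither the vorticity nor the circulations.

\begin{lemma}\label{L:model}
A smooth field with an elliptic vortex line can be $C^\infty$-approximated by fields $v$ with a nearby Moser line $\gamma$, around which there are coordinates $(\theta,I,\tau)$, with $I\le I_0$ and $\tau\in\R/\Z$, such that
\begin{equation}\label{model}
dv^\flat=dI\wedge\big(d\theta-\rho(I)\,d\tau\big)\,.
\end{equation}
Here $\rho_0=\rho(0)$ is irrational, $\rho'\ne0$, and $|\rho_N|>C_N(\rho_0)$ for all large $N$.
\end{lemma}

\begin{proof}
Pass to the underlying simple line. By the perturbations (i) and (iii) of Appendix~\ref{app}, we make its circulation nonzero and its rotation number irrational. The Birkhoff normal form for time-periodic Hamiltonians then gives coordinates in which the flux form is $dI\wedge d\theta-d(H(I)+H_1)\wedge d\tau$, with $H_1$ flat along the line.

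Let $\chi$ be a cutoff equal to $1$ near $0$. Adding $\chi(I/\eta)H_1\,d\tau$ removes $H_1$ near the line, and this form tends to $0$ in $C^\infty$ as $\eta\to0$. Adding a small multiple of $I^2d\tau$, cut off, makes $\rho_1\ne0$.

Finally, let $N_0$ be large. By Borel's lemma there is a smooth function $H_2(I)=O(I^{N_0})$ whose higher Taylor coefficients are as large as we please. The form $\chi(I/\eta)H_2\,d\tau$ tends to $0$ in $C^{N_0}$ as $\eta\to0$. Adding it and taking $I_0$ small gives the required field.
\end{proof}

\subsection{Proof of Theorem~\ref{T:C}}

The last assertion of the theorem follows from Lemma~\ref{L:generic} and Proposition~\ref{P:two}(2).

For fixed $t$, the map $\cS_t$ is continuous on an open subset of $\SVect^\infty(M)$~\cite{EM70}. So the function $d_R$ in~\eqref{dR} is upper semicontinuous, and the sets $\{d_R\ge1/n\}$ are closed. If their union is residual in $\cE$, then the union of their interiors is dense in $\cE$, by Baire's theorem. It therefore suffices to prove that $\{d_R=0\}\cap\cE$ is meagre.

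Suppose it is not. Then $\mathcal Z=\{d_R=0\}\cap\cR$ is dense in some nonempty open set $\mathcal U\subset\cE$. The trajectory of each field in $\mathcal Z$ has in its $C^7$ closure a steady state belonging to a fixed compact subset of $C^7$. By Theorem~\ref{T:B}, this steady state is not twisting.
\medskip

\noindent{\bf Step 1:} We produce a limiting steady state. Take $v\in\mathcal U$ as in Lemma~\ref{L:model}, with $I_0$ so small that $\rho$ is injective modulo $1$. Call $I\in(0,I_0)$ \emph{resonant} if $\rho(I)$ is rational, and enumerate the resonant values.

If $\rho(I_*)=p/q$, add to $v^\flat$ a small multiple of $\cos2\pi(q\theta-p\tau)\,d\tau$, cut off by a function of $I$ equal to $1$ near $I_*$. In the variables $(\theta-p\tau/q,I)$, the vortex lines obey an autonomous Hamiltonian system with a nondegenerate extremum on $\{I=I_*\}$. This gives an elliptic line, and a further small perturbation makes it a Moser line.

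Moser lines persist, and $\mathcal Z$ is dense in $\mathcal U$. So there are fields $v_j\in\mathcal Z$, with $v_j\to v$, such that $v_j$ has a Moser line within distance $1/j$ of each of the first $j$ resonant tori. Let $\gamma_j$ be the continuation of $\gamma$ for $v_j$. Let $u_j$ be a steady state as above in the closure of the trajectory of $v_j$.

By Lemma~\ref{L:limit} we can choose a point $w_j$ of this trajectory, with particle map $\Phi_j$, such that $\|w_j-u_j\|_7<1/j$ and the images under $\Phi_j$ of the $j$ lines just chosen are within $1/j$ of Moser lines of $u_j$. Passing to a subsequence, $u_j$ and $w_j$ converge in $C^7$ to a steady state $u$. By Lemma~\ref{L:limit} again, we may assume that $\Phi_j(\gamma_j)$ converges to a Moser line $\gamma_*$ of $u$ with rotation number $\rho_0$.

Fibre a neighbourhood of $\gamma_*$ by discs transverse to $\rot u$, and let $\Sigma$ be one of them. Let $f$ and $f_j$ be the return maps of $\rot u$ and $\rot w_j$ to $\Sigma$.
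\medskip

\noindent{\bf Step 2:} We show that a punctured neighbourhood of $\gamma_*\cap\Sigma$ is continuously foliated by $f$-invariant graphs $\Gamma_I$, where $\Gamma_I$ encloses the area $I$ and has rotation number $\rho(I)$.

Consider two invariant solid tori around the same closed line, each of less than half the volume of $M$, with minimal flows on their boundaries. The boundaries are equal or disjoint. The solid tori and their complements are connected, and the solid tori intersect but do not cover $M$. Hence they are nested, in the order of their volumes.

Let $I$ be small, with $\rho(I)$ Diophantine. By (M), for large $j$ the field $v_j$ has an invariant solid torus $N_j(I)$ close to the one of $v$ bounded by the level $I$. The map $\Phi_j$ preserves volume. We compare $\Phi_jN_j(I)$ with the continuations for $w_j$ of the small solid tori that (M) provides around $\gamma_*$. This shows that, for large $j$, the boundary of $\Phi_jN_j(I)$ meets $\Sigma$ within a fixed compact annulus on which $f$ is a monotone twist map. This annulus can be chosen locally uniformly in $I$, and so that it shrinks to $\gamma_*\cap\Sigma$ as $I\to0$.

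The transverse discs fibre $\Phi_jN_j(I)$ over the circle, and its core $\Phi_j(\gamma_j)$ is a section of this fibration. So $\Phi_jN_j(I)\cap\Sigma$ is a single meridian disc. The flux through a meridian disc, and the rotation number modulo $1$ on its boundary, do not depend on the disc and are preserved by $\Phi_j$. Hence the area of this disc tends to $I$, and $f_j$ has rotation number $\rho(I)$ on its boundary.

By (B), these boundaries are graphs over the angle in the normal form~\eqref{BNF} of $f$. Their Lipschitz constants are bounded uniformly in large $j$, and locally uniformly in $I$. A diagonal subsequence gives limit graphs $\Gamma_I$ for a countable dense set of small $I$. They are $f$-invariant, ordered, and have the stated areas and rotation numbers.

The area between $\Gamma_I$ and $\Gamma_{I'}$ is $|I-I'|$. Together with the Lipschitz bound, this shows that $I\mapsto\Gamma_I$ extends continuously to all small $I>0$. Distinct graphs are disjoint because their rotation numbers differ. This proves the claim.
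\medskip

\noindent{\bf Step 3:} We show that $u$ is a Beltrami field near $\gamma_*$. Let $Y$ be the set of points in a small invariant neighbourhood of $\gamma_*$ along whose entire vortex line~\eqref{belt} holds. It is closed and invariant.

Let $I$ be small and resonant, with $\rho(I)=p/q$ in lowest terms. Take any $I'<I<I''$ from the countable set of Step~2. For large $j$, the corresponding Moser line of $v_j$ lies in $N_j(I'')\setminus N_j(I')$. Therefore Moser lines of the fields $u_j$ accumulate at a point of $\Gamma_I$. By Lemma~\ref{L:flat} and the convergence $u_j\to u$, this point belongs to $Y$. Being closed and invariant, $Y\cap\Gamma_I$ contains a periodic orbit of $f$, whose period is $q$.

Suppose that an open rectangle $D$, in the coordinates given by $\theta$ and the label $I$ of the leaf, misses $Y$. By Poincar\'e recurrence, $f^l(D)\cap D\ne\emptyset$ for some $l\ge1$. This open set meets a resonant leaf with $q>l$. On that leaf, $D$ lies in one of the $q$ arcs complementary to the periodic orbit just found. But $f^l$ maps each of these arcs to a different one, a contradiction.

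So $Y$ is dense near $\gamma_*$, and~\eqref{belt} holds in a neighbourhood of $\gamma_*$. There $u=\kappa\rot u$ with $\kappa$ constant, and $\kappa\ne0$ because $\cA(\gamma_*)\ne0$. In particular, $u$ is smooth near $\gamma_*$.
\medskip

\noindent{\bf Step 4:} We compute the Birkhoff invariants of $\gamma_*$. Take smooth normal form coordinates $(\theta_*,I_*)$, in which
$$
f(\theta_*,I_*)=\big(\theta_*+\rho_*(I_*),I_*\big)+O(I_*^\infty)\,,\qquad\rho_*(0)=\rho(0)\,.
$$
The curve $\Gamma_I$ surrounds the origin and encloses the area $I$, so it contains a point with $I_*=I$. Fix $N$, and let $n=[I^{-N}]$. Under $f^n$, the lifted angle $\theta_*$ of this point advances by $n\rho_*(I)+O(I^\infty)$.

On the other hand, $f|_{\Gamma_I}$ is a circle homeomorphism with rotation number $\rho(I)$, and the lifts of $\theta$ and $\theta_*$ differ by a bounded function. So the same advance equals $n\rho(I)+O(1)$. Hence $\rho_*(I)-\rho(I)=O(I^N)$ for every $N$, and $\gamma_*$ has the same Birkhoff invariants as $\gamma$.

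By Lemma~\ref{L:model}, these invariants satisfy $|\rho_N|>C_N(\rho_0)$ for all large $N$. This contradicts Step~3 and Lemma~\ref{L:beltrami}, and the theorem follows. \qed

\appendix

\section{Generic closed vortex lines}\label{app}

We prove Lemma~\ref{L:generic} by the usual induction on the period, cf.~\cite{Ro70}, checking that all perturbations can be made at the level of the velocity.

We work in a $C^2$-bounded open set of fields. There the vorticities are uniformly Lipschitz, so the periods of closed vortex lines are bounded below by some $t_0>0$. Let $\cP(v;t,a)$ be the set of closed vortex lines of $v$ with period at most $t$ and $|\cA|\ge a>0$.

If $v_n\to v$ in $C^2$, then every sequence $\gamma_n\in\cP(v_n;t,a)$ has a subsequence converging to an element of $\cP(v;t,a)$. Indeed, the bound on the circulation prevents collapse to a point. If all elements of $\cP(v;t,a)$ are nondegenerate, this set is therefore finite, and for nearby fields it consists of some of their unique continuations. This proves the openness of $\cO_T$ and the last assertion of the lemma.

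To prove density, let $\gamma$ be a simple closed vortex line. Choose a small smooth chart $(x,z)\in\R^2\times\R$ that meets $\gamma$ in one arc $x=X(z)$ and avoids any given finite set of other simple lines. The function $X$ is of class $C^k$. Add to $v^\flat$ the $C^k$ form
$$
\chi(z)\,\psi(x-X(z))\,dz\,,
$$
where $\chi\ge0$ and $\psi$ are smooth with small supports, and $\int\chi=1$. Then restore incompressibility by an exact form. We use three choices of $\psi$.
\begin{itemize}
\item[(i)] If $\psi$ is constant near $0$, the vorticity is unchanged near $\gamma$, and $\cA(\gamma)$ changes by $\psi(0)$.
\item[(ii)] If $\psi$ is linear near $0$, the return point of $\gamma$ is displaced. The derivative of the displacement with respect to $d\psi(0)\in\R^2$ is invertible.
\item[(iii)] If $\psi$ is a quadratic form near $0$, then $\gamma$ is unchanged. The derivative of the linearized return map with respect to this form is onto the tangent space of $SL_2(\R)$.
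\end{itemize}
To verify (ii) and (iii), note that the added vorticity is $\chi(z)$ times a nonvanishing multiple of the planar Hamiltonian field of $\psi$. As $\chi$ concentrates at a point, variation of constants shows that these derivatives tend, up to fixed isomorphisms, to $d\psi(0)\mapsto J\nabla\psi(0)$ and $D^2\psi(0)\mapsto JD^2\psi(0)$. Both maps are isomorphisms.

We claim that, for all $t$ and $a$, the fields for which every element of $\cP(v;t,a)$ is nondegenerate are dense. This is trivial for $t<t_0$. Assume it for $t/2$ and all $a$.

A multiply covered element of $\cP(v;t,a)$ covers a simple element of $\cP(v;t/2,at_0/t)$. By the inductive hypothesis, we may assume that the latter set is finite and consists of nondegenerate lines. By (iii), we may also assume that none of their multipliers is a root of unity. The multiply covered elements of $\cP(v;t,a)$ are then nondegenerate, hence isolated. So the simple elements form a compact set.

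Cover this compact set by finitely many local return maps. By (ii), there is a finite-dimensional linear family of perturbations such that, for each of these return maps $P_\lambda$, the map $(x,\lambda)\mapsto P_\lambda(x)-x$ is a $C^1$ submersion. Its zero set is a $C^1$ manifold of the same dimension as the parameter space. By Sard's theorem, there are arbitrarily small $\lambda$ that are regular values of the projections of all these manifolds. For such $\lambda$ all the fixed points are nondegenerate, which proves the claim.

Finally, take $t=T$ and $a=1/T$. By (i), we can vary independently the circulations of the finitely many underlying simple lines, and so make all the circulations in $\cP(v;T,1/T)$ distinct. \qed

\end{document}
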